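\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{step}{Step}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\dto}{\dashrightarrow}
\setenumerate{label=(\arabic*),font=\normalfont}

\title{Real flops and the Nash conjecture for complete threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

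\begin{document}

\begin{abstract}
We prove that every closed connected orientable $3$-manifold is the real locus of a smooth complete algebraic variety which is rational over $\bR$. This is false for projective varieties, and it was proved by Koll\'ar for Moishezon manifolds. Our varieties are schemes, obtained from a projective threefold by flopping disjoint curves, each of which has a standard Zariski neighborhood.
\end{abstract}

\maketitle

\section*{Introduction}

Nash conjectured that every closed connected manifold is the real locus of a rational variety \cite{Nas52}. For smooth projective varieties this fails in every dimension $n\geq 2$. The case of surfaces goes back to Comessatti \cite{Com14}. Koll\'ar used the minimal model program to show that very few orientable $3$-manifolds occur \cite{Kol98}. Viterbo proved that no real component of a smooth projective uniruled variety of dimension at least three has a metric of negative curvature (see \cite{Kha02}).

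The obstruction is not topological: any two closed connected manifolds of the same dimension are related by differentiable blow-ups and blow-downs, by Benedetti and Marin \cite{BM92} in dimension three and by Mikhalkin \cite{Mik97} in general. Building on \cite{BM92}, Koll\'ar proved that every closed connected $3$-manifold is the real locus of a real \emph{Moishezon manifold} bimeromorphic to $\bP^3$ \cite{Kol02}. He approximates a knot by a rational curve, adjusts its normal bundle by blowing up conjugate centers, and flops it. Such a flop exists as an algebraic space, but there is no reason for it to be a scheme.

Complete algebraic varieties lie between these two classes. They have affine charts, and no curve on them is numerically trivial, but neither Mori theory nor symplectic geometry is available. The purpose of this paper is to settle the Nash conjecture in this class for orientable $3$-manifolds.

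\subsection{Results}

\begin{theorem}[Complete rational models]\label{thm:main}
Let $M$ be a closed connected orientable $3$-manifold. Then there is a smooth complete variety $X$ over $\bR$ which is birational to $\bP^3_\bR$ and whose real locus is diffeomorphic to $M$.

Moreover, $X$ is obtained by Atiyah flops along disjoint curves from a smooth projective threefold whose real locus is the connected sum of $a=\dim H_1(M,\bF_2)$ copies of $\bR\bP^3$.
\end{theorem}

In particular, the theorems of Koll\'ar and Viterbo on projective threefolds do not extend to proper schemes (Corollary~\ref{cor:hyp}).

As in Hironaka's non-projective threefold \cite[Appendix~B]{Har77}, we exploit the fact that being a scheme is a local property. A link can be flopped within the category of schemes as soon as each component, taken alone, is algebraically standard. The way in which the components are linked is irrelevant. Thus the proof has two parts.
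\begin{enumerate}
\item In Section~\ref{sect:gen} we show that $M$ is obtained from a blow-up of $S^3$ at finitely many points by flops along knots, each isotopic to a round circle through at most three of the points.
\item In Sections~\ref{sect:diffeo} and \ref{sect:const} we move these circles into position by birational diffeomorphisms, a different one for each circle, and glue the flops.
\end{enumerate}
The use of flops and of conjugate blow-ups is taken from \cite{BM92,Kol02}. The birational diffeomorphisms are three-dimensional versions of the twisting maps used for surfaces in \cite{HM09,KM09}.

\begin{remark}
Koll\'ar's theorem on Moishezon manifolds also covers non-orientable manifolds. We do not treat these here, nor manifolds of dimension at least four.
\end{remark}

\begin{convention}
A variety is a separated, geometrically integral scheme of finite type. Varieties and maps are defined over $\bR$ unless stated otherwise. A rational map is \emph{regular along} a closed subset if it is regular at all complex points of the subset. The mapping class group $\Mod(\Sigma)$ of a compact oriented surface fixes the boundary pointwise, and $t_\gamma$ is the Dehn twist along $\gamma$. For standard facts on these groups and on Dehn surgery we refer to \cite{FM12,Rol76}.
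\end{convention}

\section{Preliminaries}

\subsection{Topological flops}

\begin{definition}
Let $K$ be a knot with meridian $\mu$ in an oriented $3$-manifold. A \emph{flop} along $K$ is a Dehn surgery whose slope has intersection number $\pm2$ with $\mu$.
\end{definition}

In terms of a longitude $\lambda$, these slopes are $p\mu+2\lambda$ with $p$ odd. The inverse of a flop is a flop, and flops preserve $H_1(-,\bF_2)$. By general position, a sequence of flops can be performed simultaneously along a link.

Suppose that $K$ is the core of a M\"obius band contained in an embedded surface $F$. Then the boundary of the band is the slope of a flop, and after this flop the band can be replaced by a disc. We say that the flop \emph{removes a crosscap} from $F$.

The following result is due to Benedetti and Marin. We include a short proof.

\begin{proposition}[\cite{BM92}]\label{prop:BM}
A closed connected orientable $3$-manifold $M$ is obtained by flops from the connected sum of $a=\dim H_1(M,\bF_2)$ copies of $\bR\bP^3$.
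\end{proposition}

\begin{proof}
Assume $a>0$, and take a connected surface $F$ representing a non-zero class in $H_2(M,\bF_2)$. If $F$ is orientable, then it is two-sided and non-separating, and we make it non-orientable by adding a tube from one side to the other. After removing all crosscaps but one, we find an embedded $\bR\bP^2$, and hence a connected summand $\bR\bP^3$. By induction, we are reduced to the case $a=0$.

In this case, present $M$ as an integral surgery on a link in $S^3$ \cite{Lic62}. The linking matrix is invertible modulo $2$. After adding a trivial knot with framing $1$ and sliding handles, it is the identity modulo $2$. Thus $S^3$ and $M$ are joined by a chain of $\bF_2$-homology spheres $M_i$, where $M_{i+1}$ is an integral surgery along a knot $K\subset M_i$.

The knot $K$ bounds a connected surface, which we may assume to be non-orientable by adding a half-twisted band. Removing all its crosscaps changes $M_i$ into a manifold $M_i'$ in which $K$ bounds a disc. The same flops change $M_{i+1}$ into $M_i'\#L_q$, where $L_q$ is the $q$-surgery on the trivial knot and $q$ is odd. The slopes $q$ and $q\pm2$ have intersection number $\pm2$, so $L_q$ is related by flops to $L_1=S^3$. Hence $M_i$ and $M_{i+1}$ are related by flops.
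\end{proof}

\subsection{Algebraic flops}

Let $T$ be the total space of $\cO(-1)^{\oplus2}$ on $\bP^1_\bC$. It is a small resolution of the quadric cone, and we denote the other small resolution by $T^+$.

\begin{definition}[Linear curves]
A curve $C\simeq\bP^1_\bR$ in a threefold $W$ is \emph{linear} if some Zariski neighborhood of $C_\bC$ in $W_\bC$ is isomorphic to a Zariski neighborhood of the zero section of $T$, with $C_\bC$ corresponding to the zero section.
\end{definition}

A real subbundle $\cO(-1)$ of the normal bundle of a linear curve defines a M\"obius band with core $C(\bR)$. We call the boundary of this band the \emph{algebraic slope} of $C$.

\begin{proposition}[Flops as schemes]\label{prop:glue}
Let $C_1,\dots,C_m$ be disjoint linear curves in a smooth projective threefold $W$ with orientable real locus. Then the Atiyah flop $X$ of $W$ along these curves is a smooth complete variety. Its real locus is obtained from $W(\bR)$ by the flops along $C_j(\bR)$ with the algebraic slopes.
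\end{proposition}

\begin{proof}
We first work over $\bC$. Choose a neighborhood $U_j\subset T$ of $C_j$ which misses the other curves. It is the preimage of an open subset of the cone; let $U_j^+\subset T^+$ be the preimage of the same subset. Glue each $U_j^+$ to $W\setminus\bigcup C_i$ along $U_j\setminus C_j$, and let $X_\bC$ be the resulting smooth scheme.

Let $\widetilde W$ be the blow-up of $W$ along $\bigcup C_j$. It is also the blow-up of $X_\bC$ along the new curves $C_j^+$, so $\widetilde W\to X_\bC$ is proper and surjective. Since $\widetilde W$ is projective, the diagonal of $X_\bC$ is closed and $X_\bC$ is complete.

Complex conjugation preserves both rulings of each exceptional divisor $C_j\times C_j^+$, and so it descends to $X_\bC$. Each of its orbits lies in one of the quasi-projective open sets $W\setminus\bigcup C_i$ and $U_j^+$, hence in an affine open set. Therefore $X_\bC$ descends to a variety $X$ over $\bR$.

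Finally, the boundary of a tubular neighborhood of $C_j(\bR)$ is a double cover of the torus $C_j(\bR)\times C_j^+(\bR)$. The meridian of $C_j^+(\bR)$ is the preimage of $C_j(\bR)\times\{\mathrm{pt}\}$, which is the algebraic slope.
\end{proof}

\subsection{Circles on the quadric}\label{subsect:circle}

We fix the following notation for the rest of the paper. Let
\[
Q=\{x_1^2+x_2^2+x_3^2+x_4^2=x_0^2\}\subset\bP^4,
\]
so that $Q(\bR)=S^3$. Let $P\subset S^3$ be a set of $a$ points, no four of which lie on a round circle. Let $\beta\colon V\to Q$ be the blow-up of $P$, and set $Y=V(\bR)$. Then $Y$ is the connected sum of $a$ copies of $\bR\bP^3$. We denote by $E_p\simeq\bR\bP^2$ the real exceptional surface over $p\in P$.

We will often use the coordinates
\[
z=x_1+ix_2,\qquad w=x_1-ix_2,\qquad y=(x_0,x_3,x_4),
\]
in which $Q=\{zw=q(y)\}$ for a quadratic form $q$. A \emph{circle} is a translate of the conic $\{z=w=0\}$ under the M\"obius group $O(4,1)$. We use the same letter for a circle and for its strict transforms.

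Let $C$ be a circle through exactly $k\leq3$ points of $P$. The strict transform of a round $2$-sphere containing $C(\bR)$ gives a band with core $C(\bR)\subset Y$. Let $\sigma$ be the homology class of the boundary of this band in the peripheral torus, oriented so that it runs twice along the knot.

\begin{definition}[Standard flops]\label{def:standard}
A flop in $Y$ is \emph{standard} if it is isotopic to the flop along such a knot $C(\bR)$ with slope $\sigma+d\mu$, where
\[
d=\pm1\ \text{ if }k=0,2,\qquad d\in\{0,2\}\ \text{ if }k=1,\qquad d=0\ \text{ if }k=3 .
\]
\end{definition}

For $k=0$ these are the surgeries with coefficients $\pm1/2$ along a trivial knot.

\begin{proposition}[Local models]\label{prop:local}
Let $C$ and $d$ be as in Definition~\ref{def:standard}. Then there is a finite union $Z\subset Q$ of conjugate pairs of lines, without real points, such that $C$ is linear with algebraic slope $\sigma+d\mu$ in the blow-up of $V$ along $Z$. The lines can be chosen outside any given finite set of curves.
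\end{proposition}

\begin{proof}
We may assume $C=\{z=w=0\}$, and we identify $C$ with the conic $\{q=0\}\subset\bP^2$. Let $A\subset C(\bC)$ consist of $P\cap C$ and of $3-k$ non-real points, no two of which are conjugate. Set $B=\bar A$. Let $Z$ be the union of the lines $\{z=0,\ y\in\bC s\}$ for $s\in A\setminus B$ and of their conjugates $\{w=0,\ y\in\bC\bar s\}$. Then $Z$ has no real points. Let $W$ be the blow-up of $V$ along $Z$.

We show that $C\subset W$ is linear, working over $\bC$. Blow up $\bP^2$ at the points of $A$, and then at the points of $B$ on the strict transform of the conic. In the resulting surface $S$, the conic becomes a curve $\Gamma$ with $\Gamma^2=-2$. Let $F_s$ be the exceptional curve which meets $\Gamma$ at $s$, and set
\[
M_A=\cO_{\bP^2}(1)\Bigl(-\sum_{s\in A}F_s\Bigr),\qquad
M_B=\cO_{\bP^2}(1)\Bigl(-\sum_{s\in B}F_s\Bigr).
\]
Near $\Gamma$ we have $M_A\otimes M_B=\cO(\Gamma)$. Let $q'$ be the section defining $\Gamma$. Then, near $C$, the threefold $W$ coincides with
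\[
\{z'w'=q'\}\subset\Tot(M_A\oplus M_B).
\]
Indeed, let $(u,q)$ be local parameters of $\bP^2$ at $s$. If $s\in A\setminus B$, the chart of $W$ containing $C$ is given by $z=uz'$, $w=w'$, and then $q=uq'$. The case $s\in B\setminus A$ is symmetric. If $s\in A\cap B$, the chart is $z=uz'$, $w=uw'$, and then $q=u^2q'$.

The projection from a point of $A$ is a ruling of $S$ with section $\Gamma$. Contracting the components of fibers which miss $\Gamma$, we obtain the second Hirzebruch surface. Hence a neighborhood $U$ of $\Gamma$ is an open subset of $\Tot\cO_{\bP^1}(-2)$. Every line bundle on $U$ is pulled back from $\bP^1$, and $M_A$, $M_B$ have degree $-1$ on $\Gamma$. Thus both are pull-backs of $\cO(-1)$, and we may assume that $q'$ is the tautological section. So a neighborhood of $C$ in $W$ is open in the preimage of $U$ under the multiplication map $T\to\Tot\cO(-2)$. This proves linearity.

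Let $f$ be a binary cubic form on $C\simeq\bP^1$ with zero set $A$. The normal bundle of $C$ in $W$ is the subsheaf $\cO(2)(-A)\oplus\cO(2)(-B)$ of its normal bundle in $Q$. The pair $(z,w)=(f,\bar f)$ spans a real subbundle $\cO(-1)$. Hence the band defining the algebraic slope is $\{z\in\bR f(t)\}$, $t\in\bR\bP^1$, while the band defining $\sigma$ is $\{z\in\bR\}$. As $t$ runs through $\bR\bP^1$, each non-real root of $f$ turns the line $\bR f(t)$ by $\pi$ or $-\pi$, according to the half-plane containing the root. Therefore we obtain all slopes $\sigma+d\mu$ with $|d|\leq3-k$ and $d\equiv3-k\pmod2$. The non-real roots move freely in their half-planes, which gives the last assertion.
\end{proof}

\section{Decomposition into standard flops}\label{sect:gen}

In this section we prove the following:

\begin{theorem}[Standard presentation]\label{thm:top}
Let $M$ be a closed connected orientable $3$-manifold with $\dim H_1(M,\bF_2)=a$. Then $M$ is obtained from $Y$ by surgery along a link such that the surgery along each component is a standard flop in $Y$.
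\end{theorem}

The proof uses relations between squares of Dehn twists. These squares generate the level two mapping class group \cite{Hum92}, and the number three in Definition~\ref{def:standard} parallels the cubic terms in its abelianization \cite{Sat10}. We will not need these two results.

\subsection{Good knots}

\begin{definition}
A flop along $K\subset Y$ is \emph{decomposable} if the following holds for every link $\Lambda\subset Y\setminus K$. There is a link in $Y\setminus\Lambda$, with a standard flop along each component, whose result is diffeomorphic to the result of the given flop by a diffeomorphism equal to the identity near $\Lambda$. A knot is \emph{good} if all flops along it are decomposable.
\end{definition}

These notions are invariant under isotopy. In the definition, one may replace ``standard'' by ``decomposable'': decompose the components one at a time, adding the remaining ones to $\Lambda$. For the same reason, Theorem~\ref{thm:top} follows from Proposition~\ref{prop:BM} once we know that every knot is good.

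\begin{lemma}\label{lem:slope}
If the flop along $K$ with slope $\alpha$ is decomposable, then so are the flops with slopes $\alpha\pm4\mu$. In particular, circles through at most two points of $P$ are good, and so is the trivial knot.
\end{lemma}

\begin{proof}
A surgery with coefficient $\pm1/2$ along a small meridian of $K$ is a standard flop. By a Rolfsen twist, it amounts to changing the coefficient of $K$ by $\mp2$. This proves the first assertion. Thus a knot is good if two slopes which differ by $2\mu$ are decomposable, and Definition~\ref{def:standard} provides such slopes when $k\leq2$.
\end{proof}

Let $\Sigma\subset Y$ be a compact connected oriented surface with boundary. An element of $\Mod(\Sigma)$ defines a new manifold by cutting $Y$ along $\Sigma$ and regluing. For $t_\gamma^{\pm2}$ we get the two flops along $\gamma$ with coefficients $\mp1/2$ in the framing given by $\Sigma$. For a product of such elements we get flops along curves placed on different levels of a collar of $\Sigma$. We denote by $N(\Sigma)\subset\Mod(\Sigma)$ the subgroup generated by the $t_\gamma^2$ for which $\gamma$ is a good knot.

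\begin{lemma}\label{lem:surface}
Let $K\subset\Sigma$ be a simple closed curve such that every component of $\Sigma\setminus K$ meets $\partial\Sigma$. Then $K$ is good in each of the following cases:
\begin{enumerate}
\item $t_K^2\in N(\Sigma)$.
\item $t_K^4\in N(\Sigma)$, and some flop along $K$ is decomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
By the assumption, $\Sigma$ is a regular neighborhood of a graph containing $K$. Hence an isotopy fixing $K$ moves $\Sigma$ off any given link $\Lambda\subset Y\setminus K$. In case (1), it follows that the flops given by $t_K^{2}$ and $t_K^{-2}$ are decomposable. In case (2), one of them is decomposable by Lemma~\ref{lem:slope}, and so is the other because $t_K^{\mp2}=t_K^{\pm2}t_K^{\mp4}$. Their slopes differ by $2\mu$, so $K$ is good.
\end{proof}

A crossing change passes through a curve with one double point. This curve is the union of two knots, which we call the \emph{lobes} of the crossing change.

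\begin{lemma}[Crossing changes]\label{lem:crossing}
Let $K$ and $K'$ differ by a crossing change with a good lobe. If $K$ is good, then so is $K'$.
\end{lemma}

\begin{proof}
The knot $K'$ arises from $K$ by a $\pm1$-surgery along the boundary $c$ of a small disc $D$ which meets $K$ in two points with opposite signs. Remove from $D$ small discs around these points, and attach a thin tube along the arc of $K$ which forms the good lobe. We obtain a one-holed torus $\Sigma\subset Y\setminus K$ with boundary $c$. All this takes place near the union of $K'$ and an arc, so we may assume that it avoids a given link $\Lambda\subset Y\setminus K'$.

Let $u\subset\Sigma$ be a meridian of the tube, and let $v\subset\Sigma$ run once along the lobe. Then $u$ is a trivial knot, while $v$ and $t_u(v)$ are isotopic in $Y$ to the lobe. Hence $N(\Sigma)$ contains
\[
t_u^2,\qquad t_v^2,\qquad t_ut_v^2t_u^{-1}.
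\]
The twists $t_u$ and $t_v$ satisfy the braid relation, and these three elements generate the image of the pure braid group on three strands. By the chain relation, $t_c=(t_ut_v)^6$ is the image of a pure braid. Thus $t_c\in N(\Sigma)$. Consequently a flop along $K'$ can be replaced by a flop along $K$ together with flops along good knots.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:top}}

For $I\subset P$, set $Y_I=Y\setminus\bigcup_{p\notin I}E_p$. The group $\pi_1(Y_I)$ is a free product of groups $\langle e_p\rangle$ of order two, for $p\in I$, and $H_1(Y_I,\bF_2)=\bF_2^I$. We prove that every knot in $Y_I$ is good, by induction on $\#I$. Knots are taken transversal to the surfaces $E_p$, and we write $|K|_p=\#(K\cap E_p)$.

\begin{step}
Let $I=\emptyset$, so that $Y_I=S^3\setminus P$. We use induction on the number of crossings in a diagram. Any diagram becomes a diagram of the trivial knot after changing some crossings, and the lobes of these changes have diagrams with fewer crossings. Hence the assertion follows from Lemmas~\ref{lem:slope} and \ref{lem:crossing}.
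\end{step}

From now on $I\neq\emptyset$, and the assertion is known for proper subsets of $I$. For $p\in I$ we write $e=e_p$ and $G=\pi_1(Y_{I\setminus\{p\}})$, so that $\pi_1(Y_I)=G*\langle e\rangle$. All knots below lie in $Y_I$. Those with $|K|_p=0$ are good.

\begin{step}\label{step:homotopy}
Let $k\geq1$, and assume that all knots with $|K|_p<k$ are good. We claim that, among knots with $|K|_p\leq k$, goodness depends only on the free homotopy class.

The boundary of a tubular neighborhood of $E_p$ is a sphere. Hence a loop which meets $E_p$ transversally in $l\geq1$ points determines a cyclic word $eg_1\cdots eg_l$ with $g_i\in G$, and two loops with the same cyclic word are homotopic through transversal loops. If $l\geq2$ and some $g_i$ is trivial, a homotopy removes two intersection points. By the conjugacy theorem for free products, two freely homotopic knots with $|K|_p\leq k$ are therefore joined by a homotopy through loops which meet $E_p$ at most $k$ times. A general such homotopy is a sequence of isotopies and crossing changes. Each crossing change has a lobe which meets $E_p$ at most $k/2<k$ times. Now the claim follows from Lemma~\ref{lem:crossing}.
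\end{step}

\begin{step}\label{step:square}
Let $\gamma$ and $\delta$ be good knots which meet only at the base point and represent $g,h\in\pi_1(Y_I)$. We claim that $gh^2$ is represented by a good knot $K$ with $|K|_p=|\gamma|_p+2|\delta|_p$.

Thicken $\gamma\cup\delta$ to a one-holed torus $\Sigma$, and set $K=t_\delta^{\pm2}(\gamma)$ with the sign for which $K$ represents $gh^2$. Then $K$ is non-separating in $\Sigma$, and
\[
t_K^2=t_\delta^{\pm2}\,t_\gamma^2\,t_\delta^{\mp2}\in N(\Sigma).
\]
Thus Lemma~\ref{lem:surface} applies.
\end{step}

\begin{step}\label{step:once}
We show that every knot with $|K|_p=1$ is good.

Such a knot represents an element $eg$ with $g\in G$. By Steps~\ref{step:homotopy} and \ref{step:square}, its goodness depends only on $g$, and is not affected if $g$ is multiplied by a square. The squares generate the kernel of $G\to H_1(G,\bF_2)$. Hence goodness depends only on $[K]\in\bF_2^I$. Call $\sum_{p\in I}e_p$ the \emph{full} class. If $[K]$ is not full, it is also represented by a knot which meets $E_p$ once and lies in $Y_J$ for some $J\subsetneq I$. Since $p\in I$ was arbitrary, we obtain:
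\begin{itemize}
\item[($*$)] A knot is good if its class is not full and it meets some $E_p$, $p\in I$, at most once.
\end{itemize}

It remains to find one good knot $K$ which meets each $E_p$, $p\in I$, exactly once. If $\#I\leq2$, a circle does this by Lemma~\ref{lem:slope}. If $\#I=3$, let $K$ be the circle through $I$ and set $r=3$. If $\#I\geq4$, let $K$ be any knot meeting each $E_p$ once and set $r=4$.

Divide $K$ into $r$ arcs, each of which meets $\bigcup E_p$, and join the $r$ division points to a new vertex by arcs in $Y_\emptyset$. Thicken this graph to a disc $\Sigma$ with $r$ holes in which $K$ is parallel to the outer boundary. Each $E_p$ meets $\Sigma$ in a single arc $\eta_p$, which joins a hole to the outer boundary, and every hole is reached by such an arc. We picture the holes at the vertices of a convex polygon, with the arcs $\eta_p$ pointing outwards. By ($*$), a simple closed curve in $\Sigma$ is good if it encloses a proper subset of the holes and meets some $\eta_p$ at most once.

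\emph{The case $r=3$.} Let $t_1,t_2,t_3$ be the twists along the three convex curves enclosing two holes. By the lantern relation, we can number them so that $\zeta=t_1t_2t_3$ is the product of $t_K$ and the twists around the holes. In particular $\zeta$ is central. Each convex curve meets every $\eta_p$ at most once and misses one of them. Hence $N(\Sigma)$ contains all elements $t_it_j^2t_i^{-1}$. Substituting $t_3=\zeta t_2^{-1}t_1^{-1}$, we find
\[
t_3^2\,(t_1t_2^2t_1^{-1})\,t_1^2\,(t_2t_3^2t_2^{-1})\,(t_2t_1^2t_2^{-1})\,t_2^2=\zeta^4 .
\]
Thus $t_K^4\in N(\Sigma)$. Since $K$ carries a standard flop, it is good by Lemma~\ref{lem:surface}~(2).

\emph{The case $r=4$.} Name the holes $o,A,B,C$ in cyclic order, and let $\eta$ be one of the arcs $\eta_p$ ending at $A$. Fill in the hole $o$ with a marked disc. The fundamental group $F$ of the resulting surface, based at the marked point, is free on the standard loops $A,B,C$ around the other holes. Lift the point-pushing homomorphism \cite[Section~4.2]{FM12} to a homomorphism $\Phi\colon F\to\Mod(\Sigma)$. For a simple loop $\xi$ we have
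\[
\Phi(\xi)=(t_{\xi'}t_{\xi''}^{-1})^{\pm1}\,t_o^{\,l}
\]
for some integer $l$, where $\xi'$ and $\xi''$ are the boundary curves of a neighborhood of $\xi$.

Let $\xi$ be one of the simple loops $A$, $B$, $C$, $AB$, $BC$, $AC$. Then $\xi'$ and $\xi''$ enclose proper subsets of the holes and meet $\eta$ at most once. The same holds for their images under $\Phi(B)^{\pm1}$, because $\Phi(B)$ is supported away from $\eta$. Hence $N(\Sigma)$ contains $\Phi(\xi^2)$ and $\Phi(B^{\pm1}\xi^2B^{\mp1})$. In the free group $F$ we have
\[
(ABC)^2=(AB)^2\,(B^{-1}A^{-2}B)\,B^{-2}\,\bigl(B(AC)^2B^{-1}\bigr)\,(BC^{-2}B^{-1})\,(BC)^2 .
\]
Therefore $\Phi(ABC)^2\in N(\Sigma)$. For the simple loop $ABC$, one boundary curve is $K$. The other encloses three holes and meets $\eta$ once, so it is good. Thus $t_K^2\in N(\Sigma)$, and $K$ is good by Lemma~\ref{lem:surface}~(1).
\end{step}

\begin{step}
Finally we use induction on $k=|K|_p$. Let $k\geq2$. The knot $K$ represents an element $gehe$, where $h\in G$ and $g$ is represented by a loop meeting $E_p$ in $k-2$ points. We have
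\[
gehe=(gh^{-1})(he)^2 .
\]
The elements $gh^{-1}$ and $he$ are represented by knots meeting $E_p$ in $k-2$ points and in one point, respectively. These are good. By Step~\ref{step:square}, the class of $K$ contains a good knot meeting $E_p$ in $k$ points. By Step~\ref{step:homotopy}, $K$ is good. This proves Theorem~\ref{thm:top}. \qed
\end{step}

\section{Birational diffeomorphisms}\label{sect:diffeo}

A \emph{birational diffeomorphism} is a birational map which, together with its inverse, is regular at all real points.

\subsection{Twisting maps}

Let $\ell\subset\bP^4$ be a real line disjoint from $Q(\bR)$. After a M\"obius transformation, $\ell=\{y=0\}$ in the coordinates of Section~\ref{subsect:circle}. The projection $\pi\colon Q\dto\bP^2$ from $\ell$ maps $S^3$ onto a disc $D\subset\bR^2$. Its real fibers are the orbits of the rotations $R_\theta\colon z\mapsto e^{i\theta}z$.

Let $h$ be a complex form in $y$ without zeros on $D$, and let $\bar h$ be the form with conjugate coefficients. Then
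\[
\tau_h(z:w:y)=(h^2z:\bar h^2w:h\bar h\,y)
\]
is a birational diffeomorphism of $Q$, with inverse $\tau_{\bar h}$. On $S^3$ it multiplies $z$ by $h/\bar h$. If $h=\bar h$ on $\pi(P)$, then $\tau_h$ fixes $P$ and lifts to a birational diffeomorphism of $V$.

\begin{lemma}[General position]\label{lem:general}
Let $\Gamma,\Gamma'\subset Q_\bC$ be closed subsets of dimension at most one which contain $P$ and have finite intersection. Then there are birational diffeomorphisms $\tau$ of $Q$, fixing $P$ and arbitrarily $C^\infty$-close to the identity on $S^3$, such that:
\begin{enumerate}
\item $\tau$ is regular along $\Gamma$, and $\tau(\Gamma\setminus P)\cap\Gamma'=\emptyset$.
\item $\tau^{-1}$ is regular along $\Gamma'$, and $\tau^{-1}(\Gamma'\setminus P)\cap\Gamma=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The real lines disjoint from $Q(\bR)$ are Zariski dense among all lines. Set $\Delta=\Gamma\cup\Gamma'$. For a general $\ell$ the following hold:
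\begin{itemize}
\item $\Delta$ misses $\ell$ and the plane $\{z=w=0\}$, and meets $\{zw=0\}$ in a finite set.
\item $\pi(\Gamma)\cap\pi(\Gamma')$ is finite.
\item $\Delta\cap\pi^{-1}(\pi(P))=P$.
\end{itemize}
In particular $\pi|_\Delta$ is finite. So there are only finitely many pairs $(x,x')\in(\Gamma\setminus P)\times\Gamma'$ with $\pi(x)=\pi(x')$. For each of them $\pi(x)\notin\pi(P)$, and only finitely many $\rho\in\bC^*$ carry $x$ to $x'$ under $(z:w:y)\mapsto(\rho z:\rho^{-1}w:y)$.

Consider the vector space of pairs $(h_1,h_2)$ of forms of large degree $n$ with $h_1=h_2$ on $\pi(P)$. A general pair has the following properties:
\begin{itemize}
\item $h_1$ and $h_2$ have no common zero on $\pi(\Delta)$.
\item $h_1h_2\neq0$ on $\pi(\Delta\cap\{zw=0\})$ and on $\pi(\Gamma)\cap\pi(\Gamma')$.
\item At the points $\pi(x)$ above, $h_1/h_2$ avoids the corresponding values $\rho$.
\end{itemize}
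The pairs $(h,\bar h)$ are the real points of this space. Hence we can choose such a pair with $h$ arbitrarily close to $x_0^n$. Set $\tau=\tau_h$.

At a point of $\Delta$ where $h\bar h\neq0$, the maps $\tau^{\pm1}$ are regular and preserve the fiber of $\pi$. At a point of $\Delta$ where $h\bar h=0$, exactly one factor vanishes and $zw\neq0$. There $\tau^{\pm1}$ are regular and send the point into $\ell$, hence outside $\Delta$. Both assertions follow.
\end{proof}

\subsection{Moving knots}

Let $\sG$ be the group of birational diffeomorphisms of $V$ which preserve the orientation of $Y$, and let $\overline\sG$ be its closure in the diffeomorphism group of $Y$, for the $C^\infty$-topology.

\begin{proposition}[Approximation]\label{prop:approx}
Any two isotopic embeddings $S^1\to Y$ lie in the same orbit of $\overline\sG$.
\end{proposition}

\begin{proof}
We begin with two observations.

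First, let $\theta$ be a smooth function on $D$ which vanishes near $\pi(P)$. Then the \emph{smooth twist} $x\mapsto R_{\theta(\pi(x))}x$ lifts to an element of $\overline\sG$. Indeed, $e^{i\theta/2}$ is a $C^\infty$-limit of polynomials $h$ with $h=1$ on $\pi(P)$, and diffeomorphisms which fix $P$ and converge in $C^\infty$ have convergent lifts to $Y$.

Second, every point $x\in E_p$ is moved into $S^3\setminus P$ by an element of $\sG$. Stereographic projection is a birational diffeomorphism from the blow-up of $Q$ at $p$ to $\bP^3$. Choose coordinates $v_i$ on $\bP^3$ such that $E_p=\{v_0=0\}$ and $x=(0:1:0:0)$, and such that the line $\{v_2=v_3=0\}$ misses $P\setminus\{p\}$. Set $r=(v_2^2+v_3^2)/\sum v_i^2$. Choose a real polynomial $f$ with $f(0)=1$ which vanishes on $r(P\setminus\{p\})$. Multiplying $v_0+iv_1$ by $(1+if(r))/(1-if(r))$ gives the required map.

It suffices to show that the orbits of $\overline\sG$ in the space of embeddings are open. By a partition of unity, this follows from the next claim: for an embedding $\gamma$ and a point $u\in S^1$, there is a closed interval $I$ around $u$ such that any two embeddings which are close to $\gamma$ and agree outside $I$ lie in the same orbit.

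By the second observation, we may assume $x=\gamma(u)\in S^3\setminus P$. A general round circle through $x$ is not tangent to $\gamma$, and meets $\beta\gamma(S^1)\cup P$ only at $x$. Every round circle is an orbit of a M\"obius conjugate of the rotation group. So we can choose three rotation groups $R^1,R^2,R^3$, with projections $\pi_1,\pi_2,\pi_3$, whose orbits through $x$ are such circles and have independent tangent vectors at $x$.

Let $I$ be small, and let $\gamma'$ be close to $\gamma$. Then $\pi_i\beta\gamma'$ embeds a neighborhood of $I$, and the image of $I$ is disjoint from $\pi_i(P)$ and from the image of $S^1\setminus I$. Hence every smooth function on $S^1$ supported in $I$ has the form $\theta\circ\pi_i\beta\gamma'$, with $\theta$ vanishing near $\pi_i(P)$.

Now let $\gamma'$ and $\gamma''$ be close to $\gamma$ and agree outside $I$. By the inverse function theorem,
\[
\gamma''(v)=R^3_{\theta_3(v)}R^2_{\theta_2(v)}R^1_{\theta_1(v)}\gamma'(v)\qquad(v\in I)
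\]
for small smooth functions $\theta_i$ supported in $I$. The two intermediate embeddings are still close to $\gamma$. Thus three smooth twists carry $\gamma'$ to $\gamma''$.
\end{proof}

\section{Construction of complete models}\label{sect:const}

We now place all the local models in a single projective threefold.

\begin{proposition}[Common model]\label{prop:common}
Let $K_1\cup\dots\cup K_m\subset Y$ be a link with a standard flop along each component. Then there are a smooth projective threefold $W$, a birational morphism $W\to V$ and disjoint linear curves $C_1,\dots,C_m\subset W$ such that:
\begin{enumerate}
\item $W\to V$ is an isomorphism over a Zariski neighborhood of $Y$.
\item The link $\bigcup C_j(\bR)$ with the algebraic slopes is isotopic to $\bigcup K_j$ with the given slopes.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_j\subset V$ be a circle with a slope as in Definition~\ref{def:standard}, isotopic to $K_j$ with its slope. By Proposition~\ref{prop:approx}, there are $\psi_j\in\sG$ such that $\psi_j(C_j(\bR))$ is as close to $K_j$ as we wish. Then $\bigcup\psi_j(C_j(\bR))$ is a link isotopic to $\bigcup K_j$.

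The slopes correspond automatically. Indeed, $Y$ is a rational homology sphere. So an orientation-preserving diffeomorphism of $Y$ which preserves a knot also preserves its meridian, its rational longitude and the orientation of its peripheral torus. Hence it preserves every slope.

For $j=1,\dots,m$ in turn, we choose a blow-up $\nu_j\colon W_j\to V$ along lines $Z_j$ as in Proposition~\ref{prop:local}, and an element $\tau_j\in\sG$ close to the identity. Setting
\[
\varphi_j=\psi_j\tau_j\nu_j\colon W_j\dto V,
\]
we require the following conditions:
\begin{enumerate}[label=(\alph*)]
\item $\varphi_j$, and $\psi_i^{-1}\varphi_j$ for $i>j$, are regular along $C_j$.
\item For $i<j$, the map $\varphi_i^{-1}\varphi_j$ is regular along $C_j$.
\item For $i<j$, the map $\varphi_j^{-1}\varphi_i$ is regular along $C_i$, and $\varphi_j^{-1}\varphi_i(C_i)\cap C_j=\emptyset$.
\end{enumerate}

Suppose that the choices are made for $i<j$. Let $B\subset V_\bC$ be the union of the indeterminacy loci of
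\[
\psi_j,\qquad\psi_i^{-1}\psi_j\quad(i>j),\qquad\varphi_i^{-1}\psi_j\quad(i<j),
\]
and of the curves $\psi_j^{-1}\varphi_i(C_i)$ for $i<j$. Then $\dim B\leq1$. All maps involved are birational diffeomorphisms. So the indeterminacy loci have no real points, and no non-real point of $C_i$ is sent to a real point. Hence the real points of $B$ form the knots $\psi_j^{-1}\varphi_i(C_i(\bR))$, which are disjoint from $C_j(\bR)$.

Choose $Z_j$ so that none of its lines is contained in $\beta(B)$. Then Lemma~\ref{lem:general} applies to
\[
\Gamma=P\cup\beta(C_j)\cup Z_j,\qquad\Gamma'=P\cup\beta(B).
\]
Let $\tau_j$ be the lift to $V$ of the resulting map. It is a local isomorphism along $\beta^{-1}(P)$. By the lemma, $\tau_j$ is regular along $C_j$, the inverse $\tau_j^{-1}$ is regular along $B$, and $\tau_j^{-1}(B)\cap Z_j=\emptyset$. Moreover $\tau_j(C_j)$ can meet $B$ only at images of the points of $C_j$ over $P$. These points are real, so $\tau_j(C_j)\cap B=\emptyset$ if $\tau_j$ is close enough to the identity. This gives (a), (b) and (c).

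Let $W'\subset V\times W_1\times\dots\times W_m$ be the closure of the graph of $(\varphi_1^{-1},\dots,\varphi_m^{-1})$. Each $\varphi_j^{-1}$ is regular at the real points, so $W'\to V$ is an isomorphism over a Zariski neighborhood of $Y$. By (a)--(c), the maps from $W_j$ to all the factors are regular along $C_j$. Hence $W'\to W_j$ is an isomorphism over a Zariski neighborhood of $C_j$. Thus the $C_j$ lift to linear curves in the smooth locus of $W'$, and these are disjoint by (c).

Finally, let $W\to W'$ be a projective resolution which is an isomorphism over the smooth locus \cite{Hir64}. Then (1) holds, and (2) follows from Proposition~\ref{prop:local}, because the $\tau_j$ are close to the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:top}, $M$ is obtained from $Y$ by standard flops along a link. Apply Proposition~\ref{prop:common} to this link, and let $X$ be the flop of $W$ along $C_1,\dots,C_m$. By Proposition~\ref{prop:glue}, $X$ is a smooth complete variety with $X(\bR)\simeq M$. It is birational to $Q$, which is rational over $\bR$.
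\end{proof}

\section{Applications}

\begin{corollary}[Hyperbolic real loci]\label{cor:hyp}
Every closed connected orientable hyperbolic $3$-manifold is the real locus of a smooth complete rational variety $X$. For any such $X$, no Zariski neighborhood of $X(\bR)$ is quasi-projective.
\end{corollary}

\begin{proof}
The first assertion is a case of Theorem~\ref{thm:main}. A quasi-projective neighborhood would have a smooth projective compactification. This would be a rational threefold with a hyperbolic real component, contrary to Viterbo's theorem \cite{Kha02}.
\end{proof}

\begin{corollary}[Real loci under flops]
Let $M_1$ and $M_2$ be closed connected orientable $3$-manifolds. Then the following are equivalent:
\begin{enumerate}
\item $\dim H_1(M_1,\bF_2)=\dim H_1(M_2,\bF_2)$.
\item There are smooth complete rational threefolds $X_1$ and $X_2$ with $X_i(\bR)\simeq M_i$, which differ by Atiyah flops along disjoint copies of $\bP^1_\bR$.
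\end{enumerate}
\end{corollary}

\begin{proof}
Flops preserve $H_1(-,\bF_2)$, so (2) implies (1). Assume (1). Theorem~\ref{thm:top} gives two links in the same manifold $Y$, which we may take to be disjoint. Apply Proposition~\ref{prop:common} to their union, and let $X_i$ be the flop of $W$ along the curves of the $i$-th link.
\end{proof}

\end{document}
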